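\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage{amssymb,booktabs,enumitem}
\usepackage[margin=2.7cm]{geometry}
\setlist[enumerate]{label=\normalfont(\roman*),leftmargin=2pc}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{cons}[thm]{Construction}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Lagrangian torus fibrations on all Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
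\maketitle

\begin{abstract}
We prove that every smooth Fano threefold, with its monotone K\"ahler form, is fibred by Lagrangian tori over a three-dimensional ball, with simple singularities along a trivalent graph. In particular each of the $105$ families is homeomorphic to the torus fibration attached to an affine manifold with simple singularities. Prince proved this last statement for the $17$ families of Picard rank one. Our proof moves a complete intersection in a toric variety, by a symplectic isotopy, to a position in which it has local torus symmetries.
\end{abstract}

\section{Introduction}

Smooth Fano threefolds fall into $105$ deformation families, by the work of Iskovskikh and Mori--Mukai \cite{IP,MM}. A K\"ahler form in the class $c_1(X)$ makes such a threefold into a monotone symplectic manifold, which by Moser's theorem depends only on the family. In this article we show that each of these symplectic manifolds is fibred by Lagrangian tori, with singular fibres of the kind introduced by Gross \cite{G01}.

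Prince \cite{Prince} attached to each family an affine manifold $B$ with simple singularities, and hence a topological torus fibration $\breve X(B)\to B$. He proved that $\breve X(B)$ is homeomorphic to the Fano threefold when the Picard rank is one, and that it has the expected Betti numbers and degree in the other $88$ cases. Using work of Casta\~no-Bernard--Matessi \cite{CBM09} he also obtained Lagrangian fibrations, after thickening the discriminant locus, for symplectic forms which are not compared with K\"ahler forms. Our main result removes the restriction on the rank, applies to the monotone K\"ahler form itself, and needs no thickening.

\begin{thm}\label{thm:main}
Let $X$ be a smooth Fano threefold and let $\omega$ be a K\"ahler form in the class $c_1(X)$. There is a simple Lagrangian fibration
\[
\pi\colon (X,\omega)\to B
\]
over a three-dimensional ball. The cycle $\pi^{-1}(\partial B)$ is Poincar\'e dual to $c_1(X)$.
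\end{thm}

Simple Lagrangian fibrations are defined in \S\ref{sec:affine}. The discriminant locus is a graph, every other fibre over the interior of $B$ is a smooth Lagrangian torus, and $\pi$ is smooth except over finitely many discs. Forgetting the symplectic form, we obtain the extension of \cite[Theorem~1.1]{Prince} to every rank.

\begin{cor}\label{cor:top}
For every smooth Fano threefold $X$ there is an affine manifold $B$ with simple singularities, and a homeomorphism $\breve X(B)\cong X$ which takes the class of $\pi^{-1}(\partial B)$ to $-K_X$.
\end{cor}

We make no use of the classification of six-manifolds. The main step is the following result, in which the threefold need not be Fano, together with a variant which allows nodes (Theorem~\ref{thm:tech}).

\begin{thm}\label{thm:ci}
Let $Y$ be a projective toric variety of dimension $c+3$. Let $L_1,\dots,L_c$ be globally generated line bundles with monomial sections $s_j$ such that the divisor of $s_1\cdots s_c$ is reduced. Suppose that the zero locus $X$ of a general section of $\bigoplus L_j$ is non-empty and avoids the singular locus of $Y$. Then $X$, with any K\"ahler form whose class is restricted from an ample line bundle on $Y$, admits a simple Lagrangian fibration.
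\end{thm}

\begin{rem}
The closest antecedent of Theorem~\ref{thm:ci} is the work of Ruan \cite{Ruan1,Ruan2}, who used a gradient flow to obtain non-smooth Lagrangian fibrations, with a graph as discriminant, on Calabi--Yau hypersurfaces in toric varieties. Evans--Mauri \cite{EM} gave a local Lagrangian model with such a discriminant at a negative node, and Achig-Andrango \cite{Achig} treated smoothings of toric cones. Topological fibrations on toric degenerations are studied by Arg\"uz \cite{Arguz} and Ruddat--Zharkov \cite{RZ}. Corti--Hacking--Petracci \cite{CHP} smooth Gorenstein toric Fano threefolds using Minkowski decompositions, and compute the Betti numbers of the smoothings.
\end{rem}

\begin{rem}
Several of our tools are borrowed. The degeneration is the one used for Calabi--Yau complete intersections in \cite{G05}. Cutting off the small monomials of an equation is due to Mikhalkin \cite{Mikhalkin} and Abouzaid \cite{Abouzaid}. Reduction by a circle is used to build fibrations in \cite{CBM09,AAK}, and the idea of squeezing an amoeba onto its spine through piecewise smooth symplectic surfaces is Ruan's \cite{Ruan1}. The effect of smoothing a node on the discriminant is described in \cite{CBM14}.
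\end{rem}

\begin{rem}
We construct our own affine manifolds, and do not claim that they agree with every entry in the tables of \cite{Prince}. K\"ahler classes which are not multiples of $c_1(X)$ are covered only when Theorem~\ref{thm:ci} applies to them.
\end{rem}

In \S\ref{sec:degen} we show that the equations of a complete intersection close to its toric degeneration can be altered very freely without changing its symplectic type. We use this in \S\ref{sec:tropical} to produce local torus symmetries. In \S\ref{sec:negative} we treat the curve of fixed points near a negative node, and in \S\ref{sec:fibration} we assemble the fibration. In \S\ref{sec:families} we apply the result to the $105$ families, using the tables in Appendix~\ref{sec:tables}.

\section{Affine manifolds and Lagrangian fibrations}\label{sec:affine}

We use the following local models; see \cite[\S2]{G01} and \cite[\S2]{CBM09}. Throughout, $w\in\CC^\star$.
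\begin{enumerate}
\item \emph{Toric}: the moment map of $\CC^k\times(\CC^\star)^{3-k}$.
\item \emph{Generic}: the map $(|u|^2-|v|^2,|z|^2,\log|w|)$ on $\{uv=1+w\}\times\CC_z$. At $z=0$ the discriminant ends on the boundary of the base.
\item \emph{Positive}: the map $(|x_1|^2-|x_2|^2,|x_1|^2-|x_3|^2,\log|w|)$ on $\{x_1x_2x_3=1+w\}$.
\item \emph{Negative}: the projection to $\RR^3$ of a space with a circle action whose orbit space is $\RR\times\RR^2\times T^2$. The action is free except over $\{0\}\times Z'$, where it has normal weights $\pm1$. Here $Z'\subset\RR^2\times T^2$ is the pair of pants of Proposition~\ref{pro:thin}. It lies over a tripod in $\RR^2$, with a circle over each point of a leg and a theta graph over the vertex.
\end{enumerate}
The trivalent points of the discriminant are called positive and negative \emph{nodes}. The fibres over them have Euler numbers $1$ and $-1$.

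\begin{dfn}\label{dfn:simple}
A \emph{simple Lagrangian fibration} on a closed symplectic six-manifold $X$ is a continuous surjection $\pi\colon X\to B$ onto a three-manifold with corners, with the following properties.
\begin{enumerate}
\item Near each point of $B$, $\pi$ is topologically conjugate to one of the local models. We write $\Delta\subset B$ for the discriminant graph.
\item Each fibre is a smooth isotropic submanifold away from its singular set. This set is empty, a point, a smooth circle, or a theta graph with smooth edges.
\item The map $\pi$ is smooth outside the preimage of finitely many discs, which contain the negative nodes.
\item The periods of local primitives of $\omega$ on the fibres are local coordinates on $B\setminus\Delta$.
\item There is a section which is Lagrangian over the interior of $B$.
\end{enumerate}
\end{dfn}

The periods give $B_0=B\setminus\Delta$ an atlas with transition functions in $\RR^3\rtimes \mathrm{GL}(3,\ZZ)$, and its monodromy is that of the local models. So $B$ is an affine manifold with corners and simple singularities, as in \cite[\S2]{Prince}. Following \cite{G01,Prince}, we write $\breve X(B)$ for a compactification of $T^\star B_0/\breve\Lambda$, reduced along the boundary, by Gross's local models. Here $\breve\Lambda$ is the lattice of integral covectors.

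\begin{lem}\label{lem:gross}
If $\pi\colon X\to B$ is a simple Lagrangian fibration then $X$ is homeomorphic to $\breve X(B)$.
\end{lem}
\begin{proof}
Away from the discs, action-angle coordinates based at the section identify $\pi^{-1}(B_0)$ with $T^\star B_0/\breve\Lambda$. After a change near the discs this extends over $B_0$ as a homeomorphism, because the group of based homeomorphisms of $T^3$ has contractible components, indexed by $\mathrm{GL}(3,\ZZ)$ \cite{Hatcher}.

Our models are those of Gross, except that his negative fibre is singular along a figure eight. Collapse one edge of each theta graph. This is a smooth arc, so the homeomorphism type of $X$ is unchanged. Let $g_r$, $r\geq0$, be a family of maps of $T^2$ such that $g_0$ collapses the edge, and $g_r$ is a homeomorphism for $r>0$, equal to the identity for larger $r$. Then $(b,\theta)\mapsto(b,g_{|b|}\theta)$ identifies the new orbit space with $\RR^3\times T^2$. The fixed surface now has a figure eight over the vertex, which is Gross's model.
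\end{proof}

\section{Degenerating a complete intersection}\label{sec:degen}

Fix $Y$, $L_j$ and $s_j$ as in the first two sentences of Theorem~\ref{thm:ci}, and a toric embedding $Y\subset\PP^N$ by a complete linear system. Let $T$ be the compact torus of $Y$, let $\Pi_j$ be the polytope of $L_j$, and let $D_Y$ be the union of the toric divisors on which no $s_j$ vanishes identically. For a tuple $f$ of \emph{smooth} sections of the $L_j$ we put
\[
X_t(f)=\{s_1=tf_1,\ \dots,\ s_c=tf_c\},\qquad X_0=\{s_1=\dots=s_c=0\}.
\]
We work in two cases. Case (A) is the situation of Theorem~\ref{thm:ci}. Case (B) is the following form of the Cayley construction.

\begin{cons}\label{cons:B}
Let $P=P_1+\dots+P_c$ be a three-dimensional reflexive polytope, written as a Minkowski sum of lattice polytopes. Assume that the faces of each $P_j$ of dimension at most two contain no lattice points but their vertices. Each is then a point, a unit segment, a standard triangle or a unit square. If $c>1$, assume also that all edges of the polar polytope $P^\circ$ have length one. Put
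\[
Q=\Big\{(k,u)\in\RR^c\times\RR^3: k_j+\min_{P_j}u\geq0,\ \sum k_j\leq1\Big\}.
\]
The vertices of $Q$ other than $0$ are among the points $(e_j,0)$ and $((-\min_{P_j}u)_j,u)$, for $u$ a vertex of $P^\circ$. So $Q$ is a lattice pyramid. Let $(Y,L)$ be its polarised toric variety, let $L_j=L$, and let $s_j$ be the monomial $(e_j,0)$.

The divisor $D_Y\in|L|$ corresponds to the base of the pyramid, and $-K_Y=(c+1)L$. The components of $X_0$ correspond to the cones over the facets of $P^\circ$, so $X_0$ has degree $2|P^\circ\cap\ZZ^3|-6$.
\end{cons}

In case (B) we shall choose holomorphic $f$ for which $X'=X_t(f)$ has at worst ordinary double points. It is Fano, with $-K_{X'}=L$. If $c=1$ it is a section of a cone which misses the apex, so it is the toric variety $X_P$ of the spanning fan of $P$. Namikawa \cite{Namikawa} proved that a Fano threefold with Gorenstein terminal singularities deforms to a smooth Fano threefold.

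\begin{thm}\label{thm:tech}
In case \textup{(A)} let $X$ be a general complete intersection. In case \textup{(B)} let $X$ be any smoothing of $X'$. Then $X$, with a K\"ahler form in the class of $\cO_{\PP^N}(1)$, has a simple Lagrangian fibration. The cycle $\pi^{-1}(\partial B)$ is dual to $c_1(X)$, and is connected if $X$ is Fano.
\end{thm}

The proof occupies the rest of \S\S\ref{sec:degen}--\ref{sec:fibration}.

\subsection{Local structure}
Let $O_\tau\subset X_0$ be the orbit of a cone $\tau$, with affine chart $Y_\tau\times O_\tau$. Let $\Pi_j^\tau$ be the face of $\Pi_j$ formed by the monomials which do not vanish on $O_\tau$, and trivialise $L_j$ by one of them. Then $s_j$ is a character, with value $1$ on the rays of $\tau$ belonging to its divisor and $0$ on the other rays. Choosing one such ray for each $j$ splits the lattice of $\tau$ as $\ZZ^c\oplus\ZZ^{3-\dim O_\tau}$, and $\tau$ is generated by sets
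\[
\{e_1\}\times P_1^\tau,\quad\dots,\quad\{e_c\}\times P_c^\tau,\quad\{0\}\times\tau_0.
\]
Here the $P_j^\tau$ are lattice polytopes, and $\tau_0$ is spanned by the rays belonging to $D_Y$. We take $s_j$ to be a function on $Y_\tau$. In particular $X_0$ has dimension three. We call its orbits of dimension two \emph{slabs}, and those of dimension one \emph{joints}.

An index $j$ is \emph{essential} on $O_\tau$ if $P_j^\tau$ is not a point. If $j$ is inessential then $s_j$ is the coordinate on a factor $\CC$ of $Y_\tau$. An essential index is \emph{active} if $\Pi_j^\tau$ is not a point. For a set $J$ of indices, let $\tau_J$ be the face of $\tau$ spanned by $\tau_0$ and the $P^\tau_j$ with $j\in J$.

\begin{lem}\label{lem:local}
The cone $\tau_0$ is smooth, and the following hold.
\begin{enumerate}
\item On a slab with an essential index, $\tau_0=0$ and $Y_\tau=\{uv=\prod s_j^{a_j}\}$, where $a_j=1$ for active $j$. If $j\neq k$ are both active then $\Pi_j^\tau$ and $\Pi_k^\tau$ are parallel segments in case \textup{(A)}, and are the same standard triangle in case \textup{(B)}.
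\item If $j$ is active on a joint, consider $\tau_{\{j\}}$ in the lattice $\ZZ e_j\oplus\ZZ^2$. On the resulting toric threefold $s_j$ is one of: $uv$ on $\CC^2\times\CC^\star$; $uv$ on $\CC^2\times\CC$, where the last coordinate defines $D_Y$; $x_1x_2x_3$ on $\CC^3$; or, in case \textup{(B)} only, $x_1x_2$ on $\{x_1x_2=x_3x_4\}$.
\end{enumerate}
\end{lem}
\begin{proof}
On a slab the $P_j^\tau$ are intervals, of lengths $a_j$. If $\tau_0\neq0$ and $a_j>0$, one end of $P_j^\tau$ would not span a ray of $\tau$. This gives the equation in (i).

In case (B) the $P_j^\tau$ are faces of the $P_j$, the variety $Y$ is a line bundle over $D_Y$ away from the apex, and the slabs outside $D_Y$ are the cones over the edges of $P^\circ$. The claims follow from the assumptions in Construction~\ref{cons:B}.

In case (A), suppose that general sections $f_j$, $j\in J$, have a common zero on $O_\tau$. The equations $f_j=0$ for $j\in J$, and $s_k=0$ for $k\notin J$, cut the closure of $O_{\tau_J}$ in the expected dimension at that point. This intersection persists when the sections are deformed. So the general complete intersection meets the closure of $O_{\tau_J}$, and $\tau_J$ is smooth. This applies to $J=\varnothing$, and to $J=\{j\}$ with $j$ active, and gives (ii) and $a_j=1$. For two active indices on a slab $\tau_{\{j,k\}}$ is singular. So general sections have no common zero, and $\Pi_j^\tau$ and $\Pi_k^\tau$ have mixed area zero.
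\end{proof}

\subsection{Admissible sections}
Fix a toric K\"ahler form $\omega$ on $\PP^N$. Embed $Y_\tau$ in $\CC^r$ by a minimal set of monomials. The embedding in $\PP^N$ extends, by monomials, to $\CC^r\times O_\tau$. Along $O_\tau$ the two factors are $\omega$-orthogonal, since the stabiliser of $O_\tau$ fixes no vector in $\CC^r$.

\begin{dfn}
For $y\in O_\tau\subset X_0$, let $J(y)$ be the set of essential indices with $f_j(y)=0$. We call $f$ \emph{admissible} if for every such $y$ there is a complex structure $I$ on $T_yO_\tau$, tamed by $\omega$, such that the differentials $d_yf_j$, $j\in J(y)$, are complex linear for $i\oplus I$ and are independent on $T_yO_\tau$.
\end{dfn}

If $J(y)=\{j\}$ it suffices that $d_yf_j$ be complex linear on $\CC^r$, and that $|\bar\partial f_j|<|\partial f_j|$ on $T_yO_\tau$.

\begin{lem}\label{lem:sympl}
Let $f$ vary in a compact family of admissible tuples. For all small $t>0$, $X_t(f)$ is cut out transversally on each stratum of the singular locus of $Y$, on the smooth locus, and on the strata of $D_Y$. Its smooth locus is symplectic, and so is the intersection of that locus with each component of $D_Y$. Its singular points lie near points $y$ for which $\tau_{J(y)}$ is singular.
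\end{lem}
\begin{proof}
Take a sequence with $t\to0$, along which $f$ converges and points $y_t\in X_t(f)$ converge to $y\in O_\tau$. Put $J=J(y)$ and $g_j=s_j/t-f_j$. For each $j$ choose a real plane of vector fields as follows.
\begin{enumerate}
\item If $j$ is inessential, take the complex multiples of $t\,\partial/\partial s_j$.
\item If $j\notin J$ is essential, take the generators of the subgroup $\CC^\star$ given by $(e_j,0)$.
\item If $j\in J$, take constant fields on $O_\tau$, dual at $y$ to the $df_k$, $k\in J$.
\end{enumerate}
The fields in (i) and (ii) tend to zero at $y_t$. On their generators $dg_k$ tends to $\delta_{jk}$ and $\delta_{jk}f_j(y)$ respectively. So the restriction of $dg$ to the sum of the planes tends to an invertible block triangular matrix. All these fields preserve the singular locus of $Y$ and the components of $D_Y$, and transversality follows. Since $s_j(y_t)\neq0$ for essential $j\notin J$, the last claim follows too.

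Let $v$ be a unit tangent vector to $X_t(f)$ at a smooth point $y_t$, and put $\hat I=i\oplus I$. The vector $\hat Iv$ is tangent to $Y$. As $s_j$ is $\hat I$-holomorphic,
\[
dg_j(\hat Iv)=-(df_j\circ\hat I-i\,df_j)(v).
\]
This is bounded, and tends to zero for $j\in J$. We can therefore correct $\hat Iv$ to a tangent vector $v'$ of $X_t(f)$, using bounded multiples of the fields (i) and (ii) and multiples of the fields (iii) which tend to zero. Thus $v'-\hat Iv\to0$, and $\omega(v,v')>0$ for small $t$. If $v$ is tangent to a component of $D_Y$ then so is $v'$.
\end{proof}

\subsection{Ordinary double points}
Call $V\subset\PP^N$ \emph{nodal symplectic} if it is a compact symplectic submanifold away from finitely many points, near which it is a complex threefold with an ordinary double point. A \emph{smoothing} is a family $V_\eta$, with $V_0=V$, which is a smooth isotopy away from these points, and near them is part of a holomorphic deformation with smooth nearby fibres. For small $\eta>0$, $V_\eta$ is symplectic. The next fact is standard; compare \cite[\S2]{STY}.

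\begin{lem}\label{lem:nodes}
The symplectomorphism type of $V_\eta$ is independent of the smoothing. It does not change as $V$ moves in a smooth family of nodal symplectic threefolds.
\end{lem}
\begin{proof}
By versality, near a double point $V_\eta$ is the image of $\{x_1x_2-x_3x_4=\epsilon\}$ under a holomorphic embedding of a ball in $\CC^4$. This embedding is close to one which depends only on $V$. Given two smoothings, join the embeddings linearly and the values of $\epsilon$ in a small punctured disc. Outside a fixed ball the two are $C^1$-close to $V$, and we interpolate with a cut-off function. This gives an isotopy through symplectic submanifolds, to which Moser's theorem applies. The same construction works with parameters.
\end{proof}

This applies to the algebraic smoothings of $X'$. They can be embedded in $\PP^N$ by small deformations of the given embedding, since $H^1(X',-kK_{X'})=0$ for $k\geq0$.

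\section{Moving to tropical position}\label{sec:tropical}

We now alter the equations in several steps. We use constants $1\ll R_1\ll R_2\ll R_3\ll R$, chosen in this order, and $t$ is chosen after all the other data except $\eta$ in Step~7. On an orbit we use logarithmic coordinates $(x,\theta)$, in which $\omega=dp\wedge d\theta$ with $p=p(x)$ the moment map.

\subsection*{Step 1: the holomorphic equations}
Choose a function $h_j$ on the lattice points of $\Pi_j$ which is a strictly convex quadratic plus a small generic function. It induces unimodular triangulations of the faces of dimension at most two. Writing $z^m$ for the monomial sections, put
\[
f_j=\sum_{m\in\Pi_j}c_mz^m,\qquad c_m=e^{-Rh_j(m)},\qquad \ell_m=\log|c_mz^m|.
\]
On each slab and joint, the corner locus of $\max_m\ell_m$ is $R$ times a fixed tropical hypersurface $\Gamma_j$. By genericity the $\Gamma_j$ are disjoint on joints, and on slabs they cross in pairs, transversally and away from their vertices. By Lemma~\ref{lem:local}, the curves of two active indices cross only in case (B). They are then tropical lines, and cross with multiplicity one.

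A \emph{special point} of a slab is a vertex of $R\Gamma_j$, or a crossing of $R\Gamma_j$ and $R\Gamma_k$, where the indices are active. Its \emph{special region} is $K=\{|x-x_0|\leq R_3\}\subset O_\tau$, where $x_0$ is the special point.

\subsection*{Step 2: the K\"ahler form}
Reduce the standard form of $\CC^{N+1}_\zeta$ by the diagonal circle, but use the holomorphic coordinates $b(|\zeta_i|)\zeta_i$. Here $b$ is positive, non-decreasing and constant near $0$, and $b(r)=r^{R-1}$ for $r\geq\delta$. The result is a toric K\"ahler form $\omega$ on $\PP^N$ in the usual class. Where all the non-zero $|\zeta_i|$ exceed $\delta$, its moment map is $p(x)=p_{FS}(x/R)$, with $p_{FS}$ the Fubini--Study moment map.

For $\delta$ small this holds on each special region. There $R\,\partial p/\partial x$ converges, as $R\to\infty$, to a constant positive definite matrix. So up to scale the metric on $K$ is comparable with the flat metric, by constants independent of the $R_i$.

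\subsection*{Step 3: removing small monomials}
Let $\chi$ be a cut-off function equal to $1$ on $[-R_1,\infty)$ and to $0$ on $(-\infty,-2R_1]$, and put
\begin{equation}\label{eq:chi}
\chi_m=\prod_{m'\in\Pi_j}\chi(\ell_m-\ell_{m'}),\qquad f_j^\lambda=\sum_m(1-\lambda+\lambda\chi_m)c_mz^m\quad(0\leq\lambda\leq1).
\end{equation}
Near $O_\tau$, $\chi_m$ vanishes if $m\notin\Pi_j^\tau$, and is otherwise pulled back from $O_\tau$. So $f^\lambda$ is smooth, and its normal derivatives along orbits are complex linear.

We claim that $f^\lambda$ is admissible. At a zero of $f_j^\lambda$ on a slab or joint, the two largest terms have comparable size. Suppose first that the zero is not within $O(R_1)$ of a vertex of $R\Gamma_j$. Then all other terms are smaller by a factor $e^{-3R_1}$, the $\chi_m$ are locally constant, and $f_j^\lambda$ is holomorphic and close to a binomial. This covers the joints and the crossings. Near a vertex only three monomials matter, and they are affinely independent. Relative to the largest term, $|\partial f_j^\lambda|$ is then bounded below in the flat metric, and $|\bar\partial f_j^\lambda|=O(e^{-R_1})$. The claim follows from Step~2.

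By Lemmas~\ref{lem:local} and~\ref{lem:sympl}, $X_t(f^\lambda)$ is smooth in case (A). In case (B) its singular points are ordinary double points outside $D_Y$. They lie at the crossings, and on the joints where some $P_j^\tau$ is a square. By genericity all the $\chi_m$ are locally constant near them, so $X_t(f^\lambda)$ is nodal symplectic. We take $X'=X_t(f^0)$.

\subsection*{Step 4: a product form}
Near a special region we have $Y\subset\CC^2_{u,v}\times\CC_s^c\times O_\tau$, and the map to $\PP^N$ extends by monomials to this larger space. Let $\varphi$ be an invariant potential for $\omega$ on it. Let $\varphi'$ be the sum of $\varphi|_{O_\tau}$ and the standard potential of $\CC^2$. Define $\omega'$ by the potential
\[
\varphi+\gamma_1(x)\,\gamma_2\big(\delta\log(|u|^2+|v|^2)\big)(\varphi'-\varphi).
\]
Here $\gamma_1=1$ on $K$, with support in a slightly larger region, and $\gamma_2$ equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. On $\{s=0\}$ we have $\varphi'-\varphi=O(|u|^2+|v|^2)$. So as $\delta\to0$ the form $\omega'$ is uniformly close there to a convex combination of K\"ahler forms. Fix $\delta$ so that it is K\"ahler on $\{s=0\}$. On a neighbourhood of $K$, the \emph{product region}, $\omega'$ is pulled back from the product form on $\CC^2\times K$.

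\subsection*{Step 5: removing inessential terms}
The orbits on which $j$ is essential form a closed set $\Sigma_j$. Let $\beta_j\geq0$ be a $T$-invariant function equal to $1$ near $\Sigma_j$, with support in a thin neighbourhood of $\Sigma_j$. Put $\mu=(|u|^2-|v|^2)/2$. Over a neighbourhood of the support of $\gamma_1$ we take $\beta_j=\beta(\mu)$ for essential $j$, with $\beta$ supported in the product region, and $\beta_j=0$ for inessential $j$.

Replace $f_j^1$ by $\beta_jf_j^1$. The linear path between these is admissible, since nothing changes near $\Sigma_j$, and it is holomorphic near the double points.

Over $K$ our threefold is now the graph $s_j=t\beta_jf^1_j$ over a hypersurface
\begin{equation}\label{eq:conic}
uv=\epsilon(\mu)F(x,\theta)\quad\text{in }\CC^2\times K,\qquad F=\prod_j(f_j^1)^{a_j},\qquad \epsilon=(t\beta)^{\sum a_j}.
\end{equation}
The proof of Lemma~\ref{lem:sympl} applies to such hypersurfaces, for any compact family of invariant K\"ahler forms on $\CC^2\times O_\tau$. Passing to the graph changes the form by $O(t)$, which does not affect that proof.

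\subsection*{Step 6: smoothing at the crossings}
At a crossing, $F$ is a monomial times a cut-off form of $(1+z_1)(1+z_2)$, where $z_k=e^{x_k+i\theta_k}$ are coordinates on $O_\tau$. Let $\gamma(x)$ be a cut-off function equal to $1$ for $|x|\leq R_3/4$ and to $0$ for $|x|\geq R_3/2$, with derivative $O(1/R_3)$. Let $F_\kappa$ be the same monomial times
\[
1+z_1+z_2+e^{-\kappa\gamma(x)}z_1z_2,\qquad 0\leq\kappa\leq R_2,
\]
where the four terms are cut off according to their moduli, as in \eqref{eq:chi}.

For constant $\gamma$, this polynomial and its derivative vanish together only if $\kappa=0$ and $z_1=z_2=-1$. Where the four terms have comparable size, $F_\kappa$ is holomorphic. Elsewhere on its zero set $|\partial F_\kappa|$ is bounded below relative to the largest term, and $|\bar\partial F_\kappa|=O(e^{-R_1}+R_2/R_3)$. The same holds on the linear path from $F$ to $F_0$. All these functions agree near $\partial K$.

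So replacing $F$ by $F_0$ in \eqref{eq:conic} is an isotopy of nodal symplectic threefolds. Passing to $F_\kappa$ for small $\kappa$ smooths the double point, and increasing $\kappa$ to $R_2$ is a symplectic isotopy. From now on $F=F_{R_2}$. Its tropical curve has two trivalent vertices, at a distance of order $R_2$. We now also deform $\omega$ linearly to $\omega'$.

\subsection*{Step 7: smoothing on the joints}
Near a double point on a joint the threefold is $\{x_1x_2=x_3x_4=g(w)\}$, where $g$ is a positive multiple of $1+w$. It is invariant under a two-torus acting on $\CC^4$, with moment map $\nu$. Replace it by
\begin{equation}\label{eq:square}
x_1x_2=g(w),\qquad x_3x_4=g(w)+\eta\,\gamma(\nu)\gamma'(w).
\end{equation}
Here $\gamma$ and $\gamma'$ are bump functions equal to $1$ near the double point, $\gamma'(\bar w)=\gamma'(w)$, and $\eta>0$ is small.

\medskip
Let $\tilde X$ be the resulting symplectic manifold. Every step has kept the cohomology class of the form fixed. Moser's theorem and Lemma~\ref{lem:nodes} give the following.

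\begin{pro}\label{pro:isotopy}
The manifold $\tilde X$ is symplectomorphic to the threefold $X$ of Theorem~\ref{thm:tech}.
\end{pro}

\section{Negative nodes}\label{sec:negative}

Let $K$ be a special region and let $Z=\{F=0\}\subset K$. The coefficients of $F$ are non-negative, so $Z$ avoids $\{\theta=0\}$. The image $p(Z)$ is a graph which is thickened near its vertices. We remove the thickening.

\begin{pro}\label{pro:thin}
There is a Hamiltonian $\cH\colon[0,1]\times K\to\RR$ of class $C^{1,1}$, supported away from $\partial K$ and $\{\theta=0\}$, whose time-one map $\psi$ has the following properties. It is a diffeomorphism on $K\setminus Z$, and $p(\psi(Z))$ is a trivalent graph. The surface $Z'=\psi(Z)$ has an embedded circle over each point of an edge, and a theta graph over each vertex.
\end{pro}
\begin{proof}
We work near one vertex. Use homogeneous coordinates $z_k=e^{x_k+i\theta_k}$, $k=0,1,2$, in which $Z=\{\sum\chi_kz_k=0\}$. This surface is invariant under $S_3$ and under complex conjugation. Outside a ball of radius $O(R_1)$ it consists of three holomorphic cylinders.

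\emph{We first make the form symmetric.} Let $p'$ agree near the vertex with the linear map for which $dp'\wedge d\theta$ is $1/R$ times
\[
\omega_0=\sum_{k<l}d(x_k-x_l)\wedge d(\theta_k-\theta_l),
\]
and with $p$ further out. Interpolate using a slowly varying function of $\log|x|$, between the radii $10R_1$ and a large fixed multiple of $R_1$. The derivatives of $Rp_\lambda=R((1-\lambda)p+\lambda p')$ then have uniformly positive symmetric parts. So the $p_\lambda$ are diffeomorphisms, and the forms $dp_\lambda\wedge d\theta$ tame the complex structure uniformly.

Since $Z$ is holomorphic up to $O(e^{-R_1})$, the surfaces $\{(p_\lambda(x),\theta):(x,\theta)\in Z\}$ are symplectic. Such an isotopy is generated by a smooth Hamiltonian: take one which vanishes on the surface and whose vector field along it is the normal velocity. We may thus assume that the form is $\omega_0$.

\emph{Next we squeeze $Z$.} On $Z_0=Z\cap\{x_0\leq x_1,x_2\}$ we have $\chi_1=\chi_2=1$. Let $C$ be the half of $Z_0$ on which $\re(z_0/(z_1-z_2))\geq0$. On $C$ we have $x_0\leq x_1\leq x_2$, and the six images of $C$ under $S_3$ tile $Z$. Define $i_\lambda$ on $C$ by replacing $x_2$ with $x_2-\lambda(x_2-x_1)$, leaving $\theta$ unchanged, and extend it by symmetry. It is continuous, it is smooth on each tile, and it is the inclusion on the cylindrical ends.

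Put $\xi=z_0/z_1$, so that $z_2/z_1=-(1+\chi_0\xi)$. On $C$,
\[
i_1^\star\omega_0=d\log|\xi|\wedge d\big(2\arg\xi-\arg(1+\chi_0\xi)\big).
\]
Where $\chi_0=1$, this is $\re\big(2-\xi/(1+\xi)\big)$ times $d\log|\xi|\wedge d\arg\xi$. It is positive, because $|\xi|\leq1\leq|1+\xi|$. Elsewhere $\xi=O(e^{-R_1})$ and it is again positive. As $i_\lambda^\star\omega_0$ is linear in $\lambda$, it is positive for all $\lambda\in[0,1]$.

For $\lambda<1$, $i_\lambda$ is the restriction of a piecewise linear homeomorphism. The map $i_1$ sends $Z_0$ into the set lying over the leg $\{x_0\leq x_1=x_2\}$. On $Z_0$ we have $|\theta_2-\theta_1-\pi|\leq\pi/3$, so the angle $\alpha=\theta_0-(\theta_1+\theta_2)/2$ is well defined. Put $r=\min(x_1,x_2)-x_0$. By the formula above, $(r,\alpha)$ is an immersion on both halves of $Z_0$, with the same orientation. It is proper and has degree one at the end, so it identifies $Z_0$ with $[0,\infty)\times S^1$. It also factors through $i_1$.

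Over the vertex lie the three arcs $|z_k|=|z_l|\leq|z_m|$. The map $\theta$ sends them to straight segments in three different directions, which form an embedded theta graph. Hence each $i_\lambda$ is injective, and so is its piecewise linear derivative at every point. By compactness the $i_\lambda$ are uniformly bi-Lipschitz. We put $Z'=i_1(Z)$.

\emph{We now make the family preserve area.} The form $\partial_\lambda i_\lambda^\star\omega_0$ has compact support, and integral zero over $Z$ by Stokes' theorem. By symmetry its integral over $C$ is zero. So it has a compactly supported primitive on $C$ whose pull-back to $\partial C$ vanishes, and we average this so that it changes sign under conjugation. The associated Moser vector field is tangent to $\partial C$ and invariant under conjugation.

Each edge of $C$ is fixed pointwise by a transposition composed with conjugation. The vector field therefore extends continuously to $Z$ by symmetry. Composing $i_\lambda$ with its flow gives bi-Lipschitz embeddings $j_\lambda$, smooth on each tile, with the same images as the $i_\lambda$ and with $j_\lambda^\star\omega_0$ constant.

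\emph{Finally we extend.} Put $V=\partial_\lambda j_\lambda$. The form $j_\lambda^\star\iota_V\omega_0$ is closed on each tile, has continuous tangential part along the edges, and vanishes on the ends. The ends generate $H_1(Z)$, so it has a Lipschitz primitive $h$. By symmetry we may take $h=0$ on all three ends.

Along $E=\{(\lambda,j_\lambda(q))\}$ the covector $\iota_V\omega_0+\partial_\lambda h\,d\lambda$ is Lipschitz, and it pulls back to $dh$ on $[0,1]\times Z$. Nearby points of $E$ are joined in $E$ by paths whose length is comparable with their distance. Integrating along these paths shows that $h$ and this covector form a Whitney jet of class $C^{1,1}$. By Whitney's theorem \cite[Ch.~VI, Theorem~4]{Stein}, such a jet extends to a $C^{1,1}$ function $\cH$ which is smooth off $E$. We cut it off outside a neighbourhood of the moving part of $E$. Its Hamiltonian vector field is Lipschitz and equals $V$ along $E$. So its flow carries $j_0$ to $j_\lambda$, and is smooth off $Z$.
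\end{proof}

\section{Constructing the fibration}\label{sec:fibration}

We define the fibres of $\pi$ locally. For $y\in X_0$ let $A_j(y)$ be the set of $m\in\Pi_j$ such that $y$ lies in the support of $\beta_j\chi_m$. On $\Sigma_j$ this set has two elements only near $R\Gamma_j$, and three only near a vertex. The supports of the $\beta_j$ are thin. Hence, except over the inner parts of the special regions, at most one $A_j(y)$ has two elements and none has more.

\subsection{Points with three-dimensional symmetry}\label{sec:T3}
Suppose that every $A_j(y)$ has at most one element, and trivialise $L_j$ by that element if it exists. The subgroup of $T$ which preserves all the functions $s_j$ is a three-torus. It preserves $\tilde X$ near $T\cdot y$ and acts effectively. If $A_j(y)$ is empty then $\tilde X\subset\{s_j=0\}$ locally, and the action on $\tilde X$ does not depend on the trivialisation of $L_j$. We take the orbits as fibres. This is the toric model.

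\subsection{Points with two-dimensional symmetry}\label{sec:T2}
Suppose that $A_1(y)=\{m,m'\}$, and put $w=c_{m'}z^{m'}/c_mz^m$. Let $G$ be the two-torus which preserves $w$ as well as the $s_j$, with moment map $\nu$. We take the level sets of $(\nu,|w|)$ as fibres.

\begin{lem}\label{lem:T2}
For small $t$, near $T\cdot y$ the map $(\nu,w)$ identifies $\tilde X/G$ with an open subset of $\RR^2\times\CC^\star$, where $\RR^2$ is replaced by a half plane along $D_Y$. It is a submersion where $G$ acts freely. The map $(\nu,|w|)$ has the local models \textup{(i)--(iii)} of \S\ref{sec:affine}.
\end{lem}
\begin{proof}
If no index is essential at $y$, then $\tilde X$ is a small equivariant perturbation of the smooth toric variety $X_0$, for which the claim is clear.

On a slab with an essential index, we eliminate the $s_j$ and write $\tilde X$ as a hypersurface $uv=t^aF$ in $\CC^2\times O_\tau$, with $uv$ invariant under $G$. A $G$-orbit in $\CC^2\times O_\tau$ is determined by $(\nu,w,uv)$. The invariants $|u|^2$, $|v|^2$ and $x$ are Lipschitz functions of these, and are smooth where $(u,v)\neq0$. By the contraction mapping principle the equation has a unique solution $uv$ for each $(\nu,w)$.

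On a joint the $\beta_j$ are locally constant near $y$, and the index $1$ is active. The other equations say that $s_k$ is constant. So $\tilde X$ is given by $s_1=g(w)$ in one of the threefolds of Lemma~\ref{lem:local}(ii), with $g$ a positive multiple of $1+w$ near $|w|=1$. Each fibre of $w$ is a toric surface or a union of toric surfaces, and the moment map embeds its orbit space. The same holds for \eqref{eq:square}, since $\gamma(\nu)\gamma'(w)$ is constant when $\nu$ and $w$ are fixed.

It remains to compare with the models. A point of $\tilde X$ is determined by $(\nu,w)$ and the arguments of its non-zero coordinates. Near $|w|=1$ these are constrained only by $\arg(uv)=\arg(1+w)$, or by $\arg(x_1x_2x_3)=\arg(1+w)$. Two coordinates in this product vanish exactly when $w=-1$ and $\nu$ lies on a line, a half line or a tripod respectively. The models have the same description, which gives the conjugacy.

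In \eqref{eq:square} there are two such lines, one for each equation. Their images in the $\nu$-plane meet only at the old double point, where they have different values of $|w|$. So they are disjoint edges of generic type.
\end{proof}

These fibres are isotropic, since they are preimages of curves in two-dimensional reduced spaces. A fibre which contains a point with three-dimensional symmetry is the orbit of that point. So the definitions in \S\ref{sec:T3} and \S\ref{sec:T2} agree where both apply.

\subsection{The special regions}
Over $K$ we have the hypersurface \eqref{eq:conic}, with the product form. The function $\mu$ generates a circle action whose fixed set is $\{0\}\times Z$. Each reduced space projects homeomorphically to $K$. Away from $Z$ the reduced form is
\[
\omega_K+d\rho\wedge d\phi,\qquad \phi=\arg F,\qquad \rho=\tfrac12\Big(\sqrt{\mu^2+\epsilon^2|F|^2}-|\mu|\Big).
\]
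Define $W$ by $\iota_W\omega_K=d\phi$, and let $\Phi_\mu(z)$ be the result of flowing from $z$ along $W$ for time $\rho(z)$. The flow preserves $\omega_K$ and $\phi$, so differentiating gives
\[
\Phi_\mu^\star\omega_K=\omega_K+d\rho\wedge d\phi.
\]

The field $|F|^2W$ is smooth and vanishes on $Z$. We have $W(|F|^2/2)=\{\re F,\im F\}$, which is positive near $Z$. So near $Z$ the trajectories of $W$ are rays leaving $Z$, along which $\rho$ increases from zero. Away from $Z$, $\rho$ and its derivatives along $K$ tend to zero with $t$. Hence $\Phi_\mu$ is increasing along each trajectory. It extends by the identity on $Z$ to an embedding which is close to the identity and continuous in $\mu$. For $\mu\neq0$ the function $\rho/|F|^2$ is smooth, so $\Phi_\mu$ is a smooth symplectic embedding of the whole reduced space.

Let $\psi_\mu$ be the time-one map of $\gamma(\mu)\cH^{(\mu)}$. Here $\cH^{(\mu)}$ is the Hamiltonian of Proposition~\ref{pro:thin} mollified at scale $|\mu|$, and $\gamma$ is a narrow bump function with $\gamma(0)=1$. These maps are smooth for $\mu\neq0$, and converge uniformly to $\psi$ by Gronwall's inequality. We set
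\begin{equation}\label{eq:pi}
\pi=(\mu,\ p\circ\psi_\mu\circ\Phi_\mu).
\end{equation}
The fibres are preimages of Lagrangian tori in the reduced spaces, so they are Lagrangian. They are smooth away from $Z$, and $\pi$ is smooth for $\mu\neq0$. The map $(\mu,\psi_\mu\circ\Phi_\mu)$ identifies the orbit space of the circle with an open subset of $\RR\times K$, and the fixed set with $\{0\}\times Z'$. So we have the negative model at each vertex and the generic model along the edges.

Near $\partial K$, or when $\beta(\mu)=0$, we have $\psi_\mu=\mathrm{id}$. Where in addition there is three-dimensional symmetry, $\Phi_\mu$ commutes with it and \eqref{eq:pi} agrees with \S\ref{sec:T3}.

Along a leg near $\partial K$, the fibres of \eqref{eq:pi} are the level sets of $(\nu,|w\circ\Phi_\mu|)$. Both $(\nu,w)$ and $(\nu,w\circ\Phi_\mu)$ are coordinates on $\tilde X/G$. So $w\circ\Phi_\mu=\Theta_\nu(w)$ for a family of embeddings $\Theta_\nu$ of an annulus. These fix $-1$, commute with conjugation, and commute with rotations near the ends of the annulus. Repeating the construction with $\lambda\epsilon$ in place of $\epsilon$ gives such families $\Theta^\lambda_\nu$ for $\lambda\in[0,1]$, with $\Theta_\nu^0=\mathrm{id}$. We use the level sets of $(\nu,|\Theta_\nu^{\lambda(\nu)}(w)|)$, where $\lambda(\nu)$ falls from $1$ to $0$ as we move out along the leg. This joins \eqref{eq:pi} to \S\ref{sec:T2}. The fibres are still preimages of curves in reduced surfaces, and are smooth away from $Z$.

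\begin{proof}[Proof of Theorems~\ref{thm:tech} and~\ref{thm:ci}]
By Proposition~\ref{pro:isotopy} we may work on $\tilde X$. Let $B$ be the space of fibres. The fibres are compact and the local maps above are proper, so $B$ is a compact manifold with corners. Conditions (i)--(iii) of Definition~\ref{dfn:simple} hold, with one disc $\{\mu=0\}$ for each special region.

For (iv), the Arnold--Liouville theorem applies off the discs. Write \eqref{eq:pi} as $(\mu,\bar p)$. For $\pm\mu\geq0$ a primitive of the form is $\mu\,d\arg u$, respectively $-\mu\,d\arg v$, plus $\rho\,d\phi+p\,d\theta$. This last form differs from the pull-back of $p\,d\theta$ by $\psi_\mu\circ\Phi_\mu$ by an exact form. So the periods on each side are $\mu$ and $\bar p$. On a component of the disc minus $\Delta$, the form $d\arg u+d\arg v=d\phi$ has constant class $m$ on the fibres. Hence the periods across the disc are $\mu$ and $\bar p+\min(\mu,0)m$, up to constants, and these are coordinates. Along the legs near $\partial K$ the periods are $\nu$ and the area cut off in the reduced annulus, which are also coordinates.

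All our equations have non-negative coefficients, and complex conjugation is an anti-symplectic involution of $\tilde X$. The non-negative real locus meets each fibre in \S\ref{sec:T3} and \S\ref{sec:T2} exactly once. The maps $\Phi_\mu$ and $\psi_\mu$ preserve $\{\theta=0\}$, so the same is true over the special regions. This proves (v).

Finally, $\pi^{-1}(\partial B)=\tilde X\cap D_Y$. By Lemma~\ref{lem:sympl} this is isotopic to $X_t(f^0)\cap D_Y$, and the smoothings take place away from it. By adjunction it is an anticanonical divisor, so it is connected in the Fano case. In case (A) it is dual to $c_1(X)$. In case (B) a multiple of its class is restricted from $\PP^N$ and equals the same multiple of $c_1(X)$, and $H^2(X,\ZZ)$ is torsion free.
\end{proof}

\begin{eg}
For the quartic threefold take $Y=\PP^4$ and $s_1=x_1x_2x_3x_4$. Six slabs each carry a tropical quartic, which has $16$ vertices and $4$ legs ending on $\partial B$. Four joints each carry four positive nodes. The Euler number is $16-96+24=-56$, as it should be.
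\end{eg}

\section{The 105 families}\label{sec:families}

We use the numbering of \cite{MM}, in which the family found in the erratum is 4--13. We write $V_d$ and $B_d$ for the rank one families of index one and two. The $18$ toric families are fibred by their moment maps.

\subsection{Nodal toric degenerations}
Galkin \cite{Galkin} proved that the following $44$ families degenerate to toric Fano threefolds with ordinary double points:
\begin{itemize}
\item the quadric, $B_4$, $B_5$ and $V_{22}$;
\item 2--$n$ for $n=12$, $n=17$ and $19\leq n\leq32$;
\item 3--$n$ for $n=7$ and $10\leq n\leq24$;
\item 4--$n$ for $1\leq n\leq8$.
\end{itemize}
The facets of the polytope of such a toric variety are standard triangles and unit squares. So case (B) of Theorem~\ref{thm:tech} applies, with $c=1$.

\subsection{Complete intersections}
Table~\ref{tab:A} presents $33$ further families in case (A). The entries restate the descriptions in \cite{IP,MM}, and most appear in this or a similar form in \cite{CCGK}. For 2--9 and 2--13 the equations define the blow up of the curve on which a $2\times3$ matrix drops rank. For 2--15 they define the blow up of a nodal cubic at its node. For 3--9 they define a conic bundle $y_0y_1=y_2^2f_4$ over $\PP^2$.

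In each row the $L_j$ are nef, and are sums of disjoint sets of toric divisors. For a weighted projective space we take the last few coordinates, and a general hypersurface misses the singular points. Except for the double covers, $-K_Y-\sum L_j$ is ample. For a double cover of $V$ branched in $|2M|$ we have $\xi|_X=M$. So $-K_X$ is the restriction of $\epsilon\xi-K_V-(1+\epsilon)M$, which is ample for small $\epsilon>0$. Theorem~\ref{thm:tech} therefore applies to a multiple of $c_1(X)$.

\subsection{Minkowski sums}
Table~\ref{tab:B} gives six polytopes in case (B). Those of rank one are suggested by factorisations of mirror Laurent polynomials; compare \cite{Prz}. The table lists the support function $\max_Pu$, whose unit ball is $-P^\circ$. In each case this ball is the convex hull of the listed lattice points, so $P$ is reflexive. Two distinct listed points are congruent modulo $2$ only if they are opposite, so all edges of $P^\circ$ have length one.

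We identify the smoothing by its Euler number. The slab dual to an edge of $P$ of length $\ell$ carries $\ell$ tropical lines. These give $\ell+2\binom\ell2=\ell^2$ negative nodes and $\ell$ ends on $\partial B$, and $\partial B$ has no corners. Each triangle among the faces of the $P_j$ supported by a vertex of $P^\circ$ gives one positive node. Let $n_+$ be the number of these. All edges of $P$ have length at most two, and if $n_2$ of them have length two then
\[
e(X)=n_+-2n_2.
\]
The Euler numbers of all the Fano threefolds of the relevant degrees are as follows \cite{IP,MM}.
\[
\begin{array}{c|l@{\qquad}c|l}
10&\mathbf{-16},\,-14&16&\mathbf{-2},\,-16,\,-4,\,0\\
12&\mathbf{-10},\,-6,\,-12,\,-8,\,20&18&\mathbf{0},\,-4,\,2,\,4,\,18\\
14&\mathbf{-6},\,-4,\,-12,\,2&20&0,\,2,\,\mathbf{4},\,8
\end{array}
\]
No value is repeated in any degree. The bold entries are those we obtain, and they belong to $V_{10}$, $V_{12}$, $V_{14}$, $V_{16}$, $V_{18}$ and 2--14.

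\subsection{The outstanding families}
There remain 3--2, 3--5, 4--13 and 5--1. In their models $-K_X$ lies on the boundary of the ample cone of $Y$. We reach it by inflation.

\begin{lem}\label{lem:inflate}
In case \textup{(A)}, suppose that $Y$ is smooth and $X$ is Fano. Let $S_Y\cong\PP^1\times W$ be a component of $D_Y$ such that the $L_j$ are trivial on the factor $\PP^1$. Suppose that $S=X\cap S_Y$ is $\PP^1\times\PP^1$, with normal bundle $\cO(-1,-1)$, and that $-K_X-\epsilon S$ is the restriction of an ample class for some rational $\epsilon>0$. Then the conclusion of Theorem~\ref{thm:tech} holds for the class $c_1(X)$.
\end{lem}
\begin{proof}
Consider a symplectic form in the class $-K_X-(a-1)S$, with $a\geq1$, for which $S$ is symplectic. It has class $(a,a)$ on $S$. On a tubular neighbourhood it is therefore $d((a+r)\alpha)$, where $\alpha$ is a connection form and $r$ is the moment map of the fibres. Replace $a+r$ by a function $g(r)$ with $g'>0$ and $g(0)=1$, equal to $a+r$ away from $r=0$. This gives a symplectic form in the class $-K_X$. The operation can be performed in families, its isotopy class is independent of the choices, and for $a=1$ we may leave the form unchanged.

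Join a K\"ahler form in the class $-K_X$ linearly to one in the class $-K_X-\epsilon S$, and follow this by the isotopy of \S\ref{sec:tropical}. By Lemma~\ref{lem:sympl}, $S$ remains symplectic. Applying the operation along the whole path, and then Moser's theorem, we see that the monotone $X$ is symplectomorphic to the inflation of $\tilde X$.

By Lemma~\ref{lem:local}, an orbit in $S_Y$ with an active index would be a joint lying in no other component of $D_Y$. It would then be $\CC^\star\times\{\mathrm{pt}\}$, on which the $L_j$ are trivial. So no such orbit exists, and $\Delta$ avoids $\pi(S)$. The polygon $\pi(S)$ is simply connected, so near $S$ the fibres are the orbits of a Hamiltonian three-torus action. Perform the inflation invariantly, in action-angle coordinates based at the section. The fibres remain isotropic and the section remains Lagrangian, so $\pi$ is still a simple Lagrangian fibration.
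\end{proof}

The four models are in Table~\ref{tab:C}; compare \cite{CCGK}. For 3--2 the model is the description in \cite{MM}. For 3--5 it is the blow up of $\PP^1\times\PP^2$ along a curve of bidegree $(5,2)$ lying over a conic. For 4--13 it is the blow up of $(\PP^1)^3$ along a curve of tridegree $(3,1,1)$. In these three cases $S_Y$ is the divisor of the last fibre coordinate.

For 5--1 we blow up $\PP^4$ along the plane $\{x_3=x_4=0\}$, and then along the three exceptional lines over the coordinate points of that plane, with exceptional divisors $E_i$. Let $A$ be the class of a fibre of the map $(x_3:x_4)$. The bundle $L=2H-\sum E_i$ is globally generated, and its section $x_0x_1$ has reduced divisor. A general member is a quadric blown up along a conic and then along three exceptional lines. Here $S_Y$ is the strict transform of the first exceptional divisor, and $W$ is the toric del Pezzo surface of degree six.

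In each case $S$ is the product of $\PP^1$ with a rational curve in $W$, and the class of $S_Y$ in the table has degree $-1$ on both rulings. For $0<\epsilon<1$ the class $-K_X-\epsilon S$ is a positive combination of $\xi$, $A$, $H$ (and $H'$), or of $L$, $A$, $H$ for 5--1. It is therefore ample on $Y$, and Lemma~\ref{lem:inflate} applies.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:top}]
We have treated $18+44+33+6+4=105$ families. It remains to identify $B$. Since $\pi$ has a section, $B$ is a retract of $X$, and so it is simply connected. Its boundary is non-empty and connected, as $\pi^{-1}(\partial B)$ is. By the Poincar\'e conjecture, proved by Perelman, $B$ is a ball. The corollary follows from Lemma~\ref{lem:gross}.
\end{proof}

\appendix
\section{Tables of models}\label{sec:tables}

We write $H$ and $H'$ for hyperplane classes, $A$ for the class of a point on a factor $\PP^1$, and $E$ for an exceptional divisor. For nef classes $M_i$ on a toric variety $V$, we write $V[M_1,\dots,M_k]$ for the projective bundle whose fibre coordinates have classes $\xi-M_i$. In Table~\ref{tab:B} angle brackets denote convex hulls, $\square=[0,1]^3$, and $\square'$ is the convex hull of the non-zero vertices of $\square$. We put $\Sigma=\langle0,e_1,e_2,e_3\rangle$, write $u=u^+-u^-$ for the positive and negative parts of $u$, and set $k(a,b)=a^-+\max(0,a,b)$.

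\begin{table}[ht]
\caption{Complete intersections.}\label{tab:A}
\small
\begin{tabular}{lll@{\qquad}lll}
\toprule
Family&$Y$&$L_j$&Family&$Y$&$L_j$\\ \midrule
$V_2$&$\PP(1^4,3)$&$6$&2--10&$\PP^5\times\PP^1$&$(2,0),(2,0),(1,1)$\\
$V_4$&$\PP^4$&$4$&2--11&$\Bl_{\mathrm{line}}\PP^4$&$3H-E$\\
$V_6$&$\PP^5$&$2,3$&2--13&$\PP^4\times\PP^2$&$(2,0),(1,1),(1,1)$\\
$V_8$&$\PP^6$&$2,2,2$&2--15&$\Bl_{\mathrm{pt}}\PP^4$&$3H-2E$\\
$B_1$&$\PP(1^3,2,3)$&$6$&2--16&$\Bl_{\mathrm{plane}}\PP^5$&$2H-E,\ 2H$\\
$B_2$&$\PP(1^4,2)$&$4$&3--3&$\PP^1\times\PP^1\times\PP^2$&$(1,1,2)$\\
$B_3$&$\PP^4$&$3$&3--6&$\PP^1\times\Bl_{\mathrm{line}}\PP^3$&$A+2H$\\
2--1&$\Bl_{x_0=x_1=0}\PP(1^3,2,3)$&$6H$&3--8&$\FF_1\times\PP^2$&$H+2H'$\\
2--3&$\Bl_{x_0=x_1=0}\PP(1^4,2)$&$4H$&3--9&$\PP^2[0,0,2H]$&$2\xi$\\
2--4&$\PP^3\times\PP^1$&$(3,1)$&6--1&$\PP^1\times\PP^1\times\PP^2$&$(0,1,2)$\\
2--5&$\PP^4\times\PP^1$&$(3,0),(1,1)$&7--1&$\PP^1\times\PP^4$&$(0,2),(0,2)$\\
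2--6&$\PP^2\times\PP^2$&$(2,2)$&8--1&$\PP^1\times\PP^3$&$(0,3)$\\
2--7&$\PP^4\times\PP^1$&$(2,0),(2,1)$&9--1&$\PP^1\times\PP(1^3,2)$&$(0,4)$\\
2--9&$\PP^3\times\PP^2$&$(1,1),(2,1)$&10--1&$\PP^1\times\PP(1^2,2,3)$&$(0,6)$\\ \midrule
\multicolumn{6}{l}{Double covers: $Y=V[0,M]$ and $L_1=2\xi=\xi+(\xi-M)+M$.}\\
Family&$V$&$M$&Family&$V$&$M$\\ \midrule
2--2&$\PP^1\times\PP^2$&$(1,2)$&3--1&$(\PP^1)^3$&$(1,1,1)$\\
2--8&$\Bl_{\mathrm{pt}}\PP^3$&$2H-E$&3--4&$\PP^1\times\FF_1$&$A+H$\\
2--18&$\PP^1\times\PP^2$&$(1,1)$&&&\\
\bottomrule
\end{tabular}
\end{table}

\begin{table}[ht]
\caption{Minkowski sums. In the first five rows the sum is translated by $-(1,1,1)$. The lattice points of $-P^\circ$ are $0$, the $\pm e_i$, and those listed, where $110$ stands for $(1,1,0)$.}\label{tab:B}
\small
\begin{tabular}{llccc}
\toprule
Family&Summands; $\max_Pu$; further lattice points&Degree&$n_+$&$n_2$\\ \midrule
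$V_{10}$&$\square',\ \square'$&$10$&$8$&$12$\\
&$|u|_1-2\min_iu_i^-$;\quad $-111$\\ \addlinespace
$V_{12}$&$\langle0,e_1\rangle,\ \langle0,e_1,e_2\rangle,\ \langle e_2,e_3,e_2+e_3\rangle,\ \langle0,e_3\rangle$&$12$&$4$&$7$\\
&$k(u_1,u_2)+k(-u_3,-u_2)$;\quad $110,-011$\\ \addlinespace
$V_{14}$&$\langle0,e_1\rangle,\ \langle0,e_1,e_2\rangle,\ \langle0,e_2,e_3\rangle,\ \langle0,e_3\rangle$&$14$&$4$&$5$\\
&$k(u_1,u_2)+k(u_3,u_2)-u_2$;\quad $110,011,111$\\ \addlinespace
$V_{16}$&$\Sigma,\ \square$&$16$&$4$&$3$\\
&$|u^+|_\infty+|u^-|_1$;\quad $110,101,011,111$\\ \addlinespace
$V_{18}$&$\langle e_1,e_2,e_3\rangle,\ \square'$&$18$&$6$&$3$\\
&$|u^+|_\infty+|u^-|_1-2\min_iu_i^-$;\quad $110,101,011,\pm111$\\ \addlinespace
2--14&$\Sigma,\ -\langle0,e_1,e_2,e_3,e_1+e_2\rangle$&$20$&$8$&$2$\\
&$|u^+|_\infty+\max(u_1^-+u_2^-,u_3^-)$;\quad $110,111,\pm101,\pm011$\\
\bottomrule
\end{tabular}
\end{table}

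\begin{table}[ht]
\caption{Models used with Lemma~\ref{lem:inflate}.}\label{tab:C}
\small
\begin{tabular}{lllll}
\toprule
Family&$Y$&$L_j$&$-K_X$&$S_Y$\\ \midrule
3--2&$(\PP^1\times\PP^1)[0,0,A+H]$&$H+2\xi$&$A+\xi$&$\xi-A-H$\\
3--5&$(\PP^1\times\PP^2)[0,0,A+H]$&$H+\xi,\ H+\xi$&$A+\xi$&$\xi-A-H$\\
4--13&$(\PP^1)^3[0,A+H]$&$H+H'+\xi$&$A+H'+\xi$&$\xi-A-H$\\
5--1&see \S\ref{sec:families}&$L=2H-\sum E_i$&$A+L$&$L-A-H$\\
\bottomrule
\end{tabular}
\end{table}

\clearpage
\end{document}
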